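\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pk}{\mathbb{P}^k}
\newcommand{\Hc}{\mathcal{H}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Jet}{Jet}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

\title[Local rigidity of equilibrium measures]{The equilibrium measure of a general endomorphism of $\mathbb{P}^k$ is locally rigid}
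\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a Zariski general endomorphism of $\Pk$ of degree $d$, with $k,d\geq2$, and let $\mu_f$ be its equilibrium measure. Y.~Zhang proved that the iterated centralizer of $f$ is trivial. We show that the commutation relation can be dropped from his theorem. If a rational map $h$ is not an iterate of $f$, then $h_*\mu_f$ is singular with respect to $\mu_f$. If an endomorphism $g$ of degree at least two is not an iterate of $f$, then $\mu_g$ is singular with respect to $\mu_f$. More generally, we determine all local holomorphic maps that send $\mu_f$ to a measure not singular with respect to some equilibrium measure.

For an arbitrary endomorphism, we prove that all such local maps come from preperiodic correspondences exactly when no holomorphic vector field preserves $\mu_f$ locally. This holds unless $f$ is postcritically finite or has a periodic algebraic plane field.
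\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results and applications}

\subsubsection{Main results}
Let $\End_d^k$ be the space of endomorphisms of $\Pk=\Pk(\C)$ of algebraic degree $d\geq2$. For $f\in\End_d^k$, we denote by $\mu_f$ the equilibrium measure, by $J_f$ its support, and by $\langle f\rangle$ the set of iterates $f^s$, $s\geq0$. The notation $\nu\not\perp\nu'$ means that two measures are not mutually singular.

For $k,d\geq2$, Zhang \cite[Theorem~A]{Z1} constructed a dense Zariski open set $U_{d,k}\subset\End_d^k$, defined over $\Q$, with the following property: if $f\in U_{d,k}$, then a dominant rational map that commutes with an iterate of $f$ lies in $\langle f\rangle$. We prove that on the same open set no functional equation needs to be assumed.

\begin{mainthm}\label{A}
Let $k,d\geq2$ and $f\in U_{d,k}$. Let $g$ be an endomorphism of $\Pk$ of any degree at least two.
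\begin{enumerate}
\item If $h:\Pk\dashrightarrow\Pk$ is a rational map with $h_*\mu_f\not\perp\mu_f$, then $h\in\langle f\rangle$.
\item If $\mu_g\not\perp\mu_f$, then $g\in\langle f\rangle$.
\item Let $\Omega$ be a connected open set meeting $J_f$, and let $\sigma:\Omega\to\Pk$ be holomorphic. Then $\sigma_*(\mu_f|_\Omega)\not\perp\mu_g$ if and only if there are $\alpha\in\PGL_{k+1}(\C)$ and integers $s\geq1$, $m,n\geq0$ such that
\[
 g=\alpha\circ f^s\circ\alpha^{-1},\qquad
 f^m\circ\alpha^{-1}\circ\sigma=f^n\quad\text{on }\Omega.
\]
\end{enumerate}
\end{mainthm}

Assertion (1) contains Zhang's theorem. Indeed, if a dominant rational map $h$ commutes with $f^m$, then $\nu=h^*\mu_f$ charges no proper algebraic set and satisfies $(f^m)^*\nu=d^{km}\nu$. By equidistribution of preimages, $\nu$ is a multiple of $\mu_f$. We do not obtain a new proof of his theorem, since the algebraic results of \cite{Z1} are used in Section~\ref{sec:general}.

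Theorem~\ref{A} is deduced from two results about arbitrary endomorphisms.

\begin{defi}
An \emph{infinitesimal symmetry} of $\mu_f$ is a nonzero germ $\xi$ of holomorphic vector field, at a point of $J_f$, whose real flow preserves $\mu_f$. Equivalently, viewing $\xi$ as a real vector field, $\int\xi\varphi\,d\mu_f=0$ for all smooth $\varphi$ supported near that point.

A \emph{plane field} is an irreducible $k$-dimensional subvariety $\Sigma$ of a Grassmann bundle $\Gr_r(T\Pk)$, $0<r<k$, that dominates $\Pk$. It may be multivalued and need not be integrable. It is \emph{periodic} if $(f^m)_*\Sigma=\Sigma$ for some $m\geq1$, where $f_*$ is the rational map induced by $Df$.
\end{defi}

\begin{mainthm}\label{B}
Let $k\geq1$, $d\geq2$ and $f\in\End_d^k$. The following are equivalent.
\begin{enumerate}
\item The measure $\mu_f$ has no infinitesimal symmetry.
\item Let $g\in\End^k_{d'}$ with $d'\geq2$, let $\Omega$ be a connected open set, and let $\sigma:\Omega\to\Pk$ be holomorphic with $\sigma_*(\mu_f|_\Omega)\not\perp\mu_g$. Then the Zariski closure of the graph of $\sigma$ has dimension $k$, dominates both factors, and is preperiodic under $f^a\times g^b$ for some $a,b\geq1$ with $d^a=d'^b$.
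\end{enumerate}
\end{mainthm}

Recall that $f$ is \emph{postcritically finite} (PCF) if each component of its critical hypersurface is preperiodic.

\begin{mainthm}\label{C}
Let $k\geq1$, $d\geq2$ and $f\in\End_d^k$. If $\mu_f$ has an infinitesimal symmetry, then $f$ is PCF or has a periodic plane field.
\end{mainthm}

Homogeneous polynomial maps of $\C^k$ show that the second alternative is needed: rotations preserve their equilibrium measure, and the radial line field is invariant. Chebyshev and Latt\`es maps show that the first is needed when $k=1$. We do not know whether it is needed when $k\geq2$.

\subsubsection{Applications}
The first application removes the dominance hypothesis from Zhang's theorem, and replaces commutation by an arbitrary semigroup relation.

\begin{cor}\label{cor:free}
Let $k,d\geq2$ and $f\in U_{d,k}$.
\begin{enumerate}
\item A nonconstant rational self-map of $\Pk$ that commutes with an iterate $f^m$, $m\geq1$, lies in $\langle f\rangle$.
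\item Let $g\notin\langle f\rangle$ be an endomorphism of degree at least two. Then the common preperiodic points of $f$ and $g$ are not Zariski dense, and $f,g$ generate a free semigroup of rank two.
\end{enumerate}
\end{cor}

The second is a theorem of Ritt type with no condition on the degrees or the dimension.

\begin{cor}\label{cor:ritt}
Suppose that $f\in\End_d^k$ is not PCF and has no periodic plane field. Then every endomorphism of degree at least two that commutes with $f$ has a common iterate with $f$.
\end{cor}

Finally, let $\Poly_d^k$ be the space of polynomial maps of $\C^k$ of degree $d$ that extend to endomorphisms of $\Pk$.

\begin{cor}\label{cor:poly}
Let $k\geq3$ and $d\geq2$. For general $f\in\Poly_d^k$, every $g\in\Poly^k_{d'}$, $d'\geq2$, with $\mu_g=\mu_f$ lies in $\langle f\rangle$.
\end{cor}

\subsection{Further context and related work}
In dimension one, pairs with $\mu_f=\mu_g$ were described by Levin--Przytycki \cite{LP}, building on Levin's discreteness theorem for local symmetries \cite{Levin}. The generic case is due to Ye \cite{Ye} and Pakovich \cite{Pak1,Pak2}. Local versions were obtained by Dujardin--Favre--Gauthier \cite{DFG} and Ji--Xie \cite{JX}; see also Bianchi--He \cite{BH} for joinings. For equilibrium measures, Ji and Xie assume that $\sigma$ respects the Julia sets and carries one measure to a measure equivalent to the other, with proportionality required when the Julia sets are smooth. By Levin's theorem, condition (1) of Theorem~\ref{B} holds for every nonexceptional rational map. So for $k=1$ our result weakens their hypotheses to nonsingularity.

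In higher dimensions, the closest work is Zhang's paper \cite{Z2} on the equality $\mu_f=\mu_g$ for regular polynomial endomorphisms, which relies on the stable manifolds of the hyperplane at infinity. He proves the statement of Corollary~\ref{cor:poly} when $k=2$ or $d'=d$. We know of no earlier result of this kind for a general element of $\End_d^k$, even with $\mu_g=\mu_f$ and $\deg g=\deg f$. Corollary~\ref{cor:ritt} should be compared with the classifications of commuting pairs by Dinh--Sibony \cite{DS02}, for multiplicatively independent degrees, and by Kaufmann \cite{Kau}, for $k=2$.

Several ideas below are borrowed. Rescaling a local symmetry along typical orbits and then invoking discreteness is the strategy of \cite{LP,JX}. The passage from nondiscreteness to a flow goes back to \cite{Levin}, and flows of symmetries also appear in \cite{DS02}. Positive currents are used to prove algebraicity in \cite{DFG}; we combine them with a classical auxiliary polynomial. Theorem~\ref{C} is in the spirit of Casale's study of invariant geometric structures on $\mathbb P^1$ \cite{Cas}.

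\subsection{Outline of the proofs}
For Theorem~\ref{B}, we consider the maps $g^m\circ\sigma\circ h$, where $h$ is a contracting inverse branch of $f^n$ and $d'^m$ is comparable to $d^n$. No distortion theorem is available to control them. Instead, we sum over $h$ and find that many of these maps have bounded mass and nearly preserve the measures, up to a constant factor.

The main step, Proposition~\ref{prop:discrete}, says that a map which is close to the identity and \emph{nearly} preserves $\mu_f$ is equal to the identity. Its proof is a renewal argument based on Kac's lemma. It follows that the rescaled maps take only finitely many values. One value then occurs for a positive proportion of all inverse branches, which forces it to be algebraic.

For Theorem~\ref{C}, the same algebraicity criterion shows that the $\ell$-jets of infinitesimal symmetries span an invariant algebraic subbundle of the jet bundle. We degenerate this subbundle along a critical hypersurface with infinite orbit, and conclude that it is the whole jet bundle for every $\ell$. This produces an expanding infinitesimal symmetry, which is impossible.

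\subsection*{Organization}
Section~\ref{sec:branches} contains the facts on inverse branches and the algebraicity criterion. Section~\ref{sec:discrete} treats approximate symmetries. Theorems~\ref{B}, \ref{C} and~\ref{A} are proved in Sections~\ref{sec:local}, \ref{sec:jets} and~\ref{sec:general}, in this order. The last section also proves the corollaries.

\subsection*{Convention}
Composition is often denoted by juxtaposition. ``General'' refers to the Zariski topology. For a signed measure, $|\nu|$ is the total variation. For a map $v$ to $\C^k$, we put $\|v\|_E:=\sup_E|v|$.

\section{Inverse branches and an algebraicity criterion}\label{sec:branches}

Fix $f\in\End_d^k$ with $k\geq1$, and write $\mu=\mu_f$ and $J=J_f$. The following standard facts can be found in \cite{DSbook}.

Let $\omega$ be the Fubini--Study form. The local potentials of $\omega_n:=d^{-n}(f^n)^*\omega$ converge uniformly to those of the Green current $T_f$. If $F$ is a homogeneous lift of $f$, then $\log\|F^n\|=O(d^n)$ locally uniformly on $\C^{k+1}\setminus\{0\}$. The measure $\mu=T_f^k$ is mixing, satisfies $f^*\mu=d^k\mu$, and charges no proper analytic set. In particular, a holomorphic function on a connected open set $\Omega$ meeting $J$ is determined by its values on $J\cap\Omega$.

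Let $U'\Subset U$ be balls in an affine chart, and let $u\leq1$ be plurisubharmonic on $U$ with $\sup_{U'}u\geq-1$. Compactness of such functions in $L^1_{\mathrm{loc}}$ and the Chern--Levine--Nirenberg inequalities give
\begin{equation}\label{eq:CLN}
 \int_{U'}|u|\,d\mu\leq C,\qquad \int_{U'}dd^cu\wedge\omega_n^{k-1}\leq C,
\end{equation}
with $C$ independent of $u$ and $n$.

For a holomorphic map $\sigma$ from a connected open set to $\Pk$, put $\sigma^*\mu_g:=(\sigma^*T_g)^k$. This is the usual pullback where $\sigma$ is injective. It charges no proper analytic set, and it vanishes if $\sigma$ has rank less than $k$ everywhere. It depends continuously on $\sigma$ for locally uniform convergence.

Two distinct inverse branches of $f^n$ on a ball have disjoint images, and each branch $h$ satisfies $\mu(h(E))=d^{-kn}\mu(E)$. Once an affine chart is fixed, $B_r$ denotes the Euclidean ball of radius $r$ about its origin.

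\begin{lem}\label{lem:branches}
Let $\Omega$ be an open set meeting $J$. There are an affine chart with $0\in J$ and $\overline{B_5}\subset\Omega$, a constant $\theta>0$, and sets $\Hc_n$ of inverse branches of $f^n$ on $B_4$, with the following properties.
\begin{enumerate}
\item If $h\in\Hc_n$ and $0\leq j\leq n$, then $f^jh\in\Hc_{n-j}$. The Fubini--Study norm of $Dh$ tends to $0$ as $n\to\infty$, uniformly on $B_4$ and in $h\in\Hc_n$.
\item For an open set $O$, let $\Hc_n(O):=\{h\in\Hc_n\mid h(B_4)\subset O\}$. Then $\liminf d^{-kn}\#\Hc_n(O)\geq\theta\mu(O)$.
\item Fix $N\geq1$. For $x\in B_1$, let $\rho(x)\leq\infty$ be the least positive multiple $n$ of $N$ such that $x\in h(B_1)$ for some $h\in\Hc_n$. Then $\int_{B_1}\rho\,d\mu<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(\hat f,\hat\mu)$ be the natural extension, whose points are backward orbits $\hat x=(x_{-n})_{n\geq0}$. By Briend--Duval \cite{BD}, there is $\chi>0$ such that almost every $\hat x$ has the following property for some $r>0$ and $C\geq1$. For every $n$, there is an inverse branch of $f^n$ on the ball of radius $r$ about $x_0$ that sends $x_0$ to $x_{-n}$ and is $Ce^{-\chi n}$-Lipschitz.

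Choose $r,C$ that work for a set of positive measure of orbits with $x_0\in\Omega$. Center the chart at a point of $\Omega$ in the support of the distribution of $x_0$ on this set. Scale it so that $\overline{B_5}\subset\Omega$ has diameter less than $r$. Let $\Hc_n$ consist of the branches $h$ on $B_4$ with $\|D(f^{n-j}h)\|\leq Ce^{-\chi j}$ for $0\leq j\leq n$. Then (1) holds.

The sets $\{\hat x\mid x_0\in B_1,\ x_{-n}=h(x_0)\text{ for some }h\in\Hc_n\}$ decrease to a set $\hat A$ of positive measure. Under $\hat x\mapsto x_0$, the measure $\hat\mu|_{\hat A}$ projects to $\theta\mu|_{B_1}$, where $\theta:=\lim d^{-kn}\#\Hc_n$. Thus $\theta>0$.

Let $O'\Subset O$ be open. For large $n$, (1) gives
\[
 \hat\mu\{\hat x\in\hat A\mid x_{-n}\in O'\}\leq d^{-kn}\mu(B_1)\,\#\Hc_n(O).
\]
By mixing, the left side tends to $\theta\mu(B_1)\mu(O')$. This proves (2).

For $\hat x\in\hat A$, the number $\rho(x_0)/N$ is at most the first return time of $\hat x$ to $\hat A$ under $\hat f^N$. Kac's lemma yields $\theta\int_{B_1}\rho\,d\mu\leq N$.
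\end{proof}

\begin{lem}\label{lem:alg}
Let $U'\Subset U$ and $B$ be balls in affine charts, and let $s:B\to\mathbb P^M$ be holomorphic. Suppose that there are $C,\theta'>0$ such that, for infinitely many $n$, one can find
\begin{itemize}
\item a holomorphic map $S_n:U\to\C^{M+1}$ with $\log\|S_n\|\leq Cd^n$;
\item at least $\theta'd^{kn}$ inverse branches $h:B\to U'$ of $f^n$ such that $\log\|S_n\circ h\|\geq-Cd^n$ and $[S_n\circ h]=s$ on $B$.
\end{itemize}
Then the Zariski closure of the graph of $s$ has dimension $k$.
\end{lem}

\begin{proof}
Suppose that this closure $X\subset\Pk\times\mathbb P^M$ has dimension at least $k+1$. Below, $c,c',C_1,C_2$ are positive constants independent of $q$ and $n$.

For large $q$, the forms of bidegree $(q,q)$ restrict on $X$ to a space of dimension at least $cq^{k+1}$. Vanishing to order $m$ at a point of $B$ imposes $O(m^k)$ linear conditions. Hence there is such a form $P$ for which $\psi(y):=P(y,s(y))$, computed with holomorphic lifts, is not identically zero and vanishes to order at least $c'q^{1+1/k}$ at the center of $B$.

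Put $u_n(x):=d^{-n}\log|P(F^n(1,x),S_n(x))|$ on $U$. For $n$ large in terms of $P$, we have $u_n\leq C_1q$. Evaluating at $h(y_1)$, where $y_1$ is a fixed point of $B$ with $\psi(y_1)\neq0$, we also get $\sup_{U'}u_n\geq-C_1q$. By \eqref{eq:CLN},
\[
 \int_{U'}dd^cu_n\wedge\omega_n^{k-1}\leq C_2q.
\]
On the other hand, each of the given branches satisfies
\[
 \int_{h(B)}dd^cu_n\wedge\omega_n^{k-1}=d^{-kn}\int_B[\operatorname{div}\psi]\wedge\omega^{k-1}.
\]
By Lelong's inequality, the last integral is at least a fixed multiple of $q^{1+1/k}$. Summing over the branches gives $q^{1+1/k}=O(q)$, which is absurd.
\end{proof}

\section{Discreteness of approximate symmetries}\label{sec:discrete}

In this section $\mu$ has no infinitesimal symmetry. Our goal is the following statement.

\begin{prop}\label{prop:discrete}
Let $\Omega$ be a connected open set meeting $J$. Let $\tau_j:\Omega\to\Pk$ be holomorphic maps that converge locally uniformly to the identity, with $|\tau_j^*\mu-\mu|(\Omega)\to0$. Then $\tau_j=\id$ for all large $j$.
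\end{prop}

Apply Lemma~\ref{lem:branches} to $\Omega$. Choose $N$ such that, for $n\geq N$, every $h\in\Hc_n$ whose image meets $B_4$ takes values in $B_5$ and is $\frac1{10}$-Lipschitz for the Euclidean norm. Let $\rho$ be the corresponding return time.

\subsection{Exact symmetries}

\begin{lem}\label{lem:exact}
There is $\varepsilon>0$ such that a holomorphic map $\tau:B_1\to\C^k$ with $\tau^*\mu=\mu$ and $\|\tau-\id\|_{B_1}\leq\varepsilon$ is the identity.
\end{lem}

\begin{proof}
Write $\tau=\id+v$. We claim that for each $A>0$ there is $\varepsilon(A)>0$ such that, whenever $\tau^*\mu=\mu$,
\begin{equation}\label{eq:nodoubling}
 \|v\|_{B_1}\leq\varepsilon(A)\quad\Longrightarrow\quad\|v\|_{B_{1/2}}\leq A^{-1}\|v\|_{B_1}.
\end{equation}
Otherwise there are counterexamples $v_j\to0$, and a subsequence of $v_j/\|v_j\|_{B_1}$ converges locally uniformly to a nonzero vector field $\xi$. For $\varphi\in C_c^\infty(B_1)$ and large $j$, we have $\int(\varphi\circ(\id+v_j)-\varphi)\,d\mu=0$. Dividing by $\|v_j\|_{B_1}$ gives $\int\xi\varphi\,d\mu=0$, so $\xi$ is an infinitesimal symmetry. This proves the claim.

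Fix $h\in\Hc_n(B_{1/4})$ with $n\geq N$, and let $p$ be its fixed point. If $v$ is small, then $h^{-1}\tau h=\id+v'$ is defined on $B_1$ and preserves $\mu$. Moreover, $\|v'\|_{B_1}\leq C\|v\|_{B_{1/2}}$, where $C$ depends only on $h$. If also $\|v\|_{B_1}\leq\varepsilon(2C)$, then $\|v'\|_{B_1}\leq\frac12\|v\|_{B_1}$. We can therefore iterate, and $h^{-i}\tau h^i=\id+v^{(i)}$ tends to the identity.

Using \eqref{eq:nodoubling} with arbitrarily large $A$, we get $\|v^{(i)}\|_{B_1}=O(\eta^i)$ for every $\eta>0$. Now $|v|\leq\|v^{(i)}\|_{B_1}$ on $h^i(B_1)$, and this set contains a ball about $p$ of radius $c^i$, for some fixed $c>0$. So $v$ vanishes to infinite order at $p$, and $v=0$.
\end{proof}

\subsection{Rescaling a map close to the identity}
A \emph{generator} is a branch $h\in\Hc_n$, with $n$ a positive multiple of $N$, whose image meets $B_1$. Its image is then contained in $B_2$. Let $\mathcal S$ be the set of all finite compositions of generators, including the identity. Each $h\in\mathcal S$ is an inverse branch of an iterate $f^{n(h)}$. We give it the weight $w(h):=d^{-kn(h)}$.

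Let $h\in\mathcal S$ and let $n<n(h)$ be a nonnegative multiple of $N$. By Lemma~\ref{lem:branches}(1), $f^nh$ is an element of some $\Hc_{n'}$, $n'\geq N$, composed on the right with generators. Hence
\begin{equation}\label{eq:suffix}
 f^nh(B_4)\cap B_4\neq\varnothing\quad\Longrightarrow\quad f^nh\text{ is $\tfrac1{10}$-Lipschitz.}
\end{equation}

Let $\tau:B_3\to B_4$ be holomorphic, with $\tau\neq\id$. Call $h\in\mathcal S$ \emph{admissible} if $\tau h(B_3)\subset h(B_4)$. In that case put
\[
 \tau_h:=h^{-1}\tau h:B_3\to B_4,\qquad v_h:=\tau_h-\id,\qquad t(h):=-\log\|v_h\|_{B_2}.
\]
Note that $v_h\not\equiv0$ and $|v_h|\leq7$. For $s\geq1$, put
\[
 E_h(s):=\{y\in B_1\mid |v_h(y)|>e^{-s}\}.
\]

\begin{lem}\label{lem:estimates}
There are constants $C_1,L>0$, independent of $\tau$, such that the following hold for admissible branches.
\begin{enumerate}
\item If $n(h)<n(h')$ and $h(y)=h'(y')$ with $y,y'\in B_1$, then $|v_{h'}(y')|\geq10|v_h(y)|$. Consequently, no point lies in more than $3s$ of the sets $h(E_h(s))$.
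\item For $t\geq1$, we have $\sum_{t(h)\leq t}w(h)\leq C_1t$.
\item If $h$ is admissible and $h_1$ is a generator with $n(h_1)\leq t(h)/L$, then $hh_1$ is admissible and $\|v_{hh_1}\|_{B_3}\leq e^{-t(h)/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $f^{n(h)}h'$ sends $y'$ to $y$ and $\tau_{h'}(y')$ to $\tau_h(y)$. So the inequality follows from \eqref{eq:suffix}. The branches $h$ with a given point in $h(E_h(s))$ have distinct lengths $n(h)$, and the corresponding values of $|v_h|$ lie in $(e^{-s},7]$. There are at most $1+(s+\log7)/\log10\leq3s$ of them.

(2) If $t(h)\leq t$, then $u:=(3t)^{-1}\log(|v_h|/7)$ is plurisubharmonic and nonpositive on $B_3$, with $\sup_{B_2}u\geq-1$. By \eqref{eq:CLN} and Markov's inequality, $\mu(E_h(Kt))\geq\frac12\mu(B_1)$ for a uniform constant $K\geq1$. Then (1) gives
\[
 \tfrac12\mu(B_1)\sum_{t(h)\leq t}w(h)\leq\sum_{t(h)\leq t}\mu\bigl(h(E_h(Kt))\bigr)\leq3Kt.
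\]

(3) Put $n=n(h_1)$ and let $y\in B_3$. The segment $\gamma$ from $h_1(y)\in B_2$ to $\tau_hh_1(y)$ has length at most $e^{-t(h)}$. The path $f^n\gamma$ starts at $y$. Since $f$ is Lipschitz on $\Pk$, we can choose $L$ so that this path has Euclidean length at most $e^{nL/2}e^{-t(h)}\leq e^{-t(h)/2}<1$. In particular, it stays in $B_4$. By uniqueness of lifts, $\gamma=h_1f^n\gamma$. Thus $\tau_hh_1(y)\in h_1(B_4)$, and both assertions follow.
\end{proof}

The next lemma says that rescaling brings $\tau$ to a definite size with definite probability, however small $\tau-\id$ is at the start.

\begin{lem}\label{lem:renewal}
For every sufficiently large $t_0$, independently of $\tau$, the following holds. Suppose that $t(\id)>t_0$. Let $\mathcal F$ be the set of admissible $h$ with
\[
 e^{-t_0}\leq\|v_h\|_{B_2}\leq\|v_h\|_{B_3}\leq e^{-t_0/2}.
\]
Then $\sum_{h\in\mathcal F}w(h)\geq\frac12$.
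\end{lem}

\begin{proof}
For $\mu$-almost every $x\in B_1$, we have $\tau(x)\neq x$, and the successive returns $x_0=x$, $x_{i+1}=f^{\rho(x_i)}(x_i)\in B_1$ are all defined. Composing the corresponding generators gives $h^{(0)}=\id,h^{(1)},\ldots$ in $\mathcal S$ with $h^{(i)}(x_i)=x$. These branches cannot all be admissible, by Lemma~\ref{lem:estimates}(1) and the bound $|v_h|\leq7$.

Let $i$ be the largest index such that $h^{(0)},\ldots,h^{(i)}$ are all admissible with $t>t_0$, and put $h=h^{(i)}$. If $\rho(x_i)\leq t(h)/L$, then $h^{(i+1)}\in\mathcal F$, by Lemma~\ref{lem:estimates}(3) and the maximality of $i$. Otherwise $x\in h(\{\rho>t(h)/L\})$.

Group the admissible branches according to the conditions $2^jt_0<t(h)\leq2^{j+1}t_0$. By Lemma~\ref{lem:estimates}(2), the points $x$ of the second kind have total measure at most
\[
 \sum_{j\geq0}C_12^{j+1}t_0\,\mu\{\rho>2^jt_0/L\}\leq4C_1L\int_{\{\rho>t_0/L\}}\rho\,d\mu.
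\]
Since $\rho$ is integrable, this is at most $\frac12\mu(B_1)$ for large $t_0$. So the sets $h(B_1)$, $h\in\mathcal F$, cover at least half of the measure of $B_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:discrete}]
Fix $t_0$ as in Lemma~\ref{lem:renewal}, with $e^{-t_0/2}\leq\varepsilon$. After passing to a subsequence, suppose that $\tau_j\neq\id$ for all $j$. Put $\delta_j:=|\tau_j^*\mu-\mu|(\Omega)$, and choose $s_j\to\infty$ with $s_j\delta_j\to0$.

For large $j$, the preceding lemmas apply to $\tau=\tau_j$. For admissible $h$, we have $w(h)(\tau_h^*\mu-\mu)=h^*(\tau^*\mu-\mu)$. Hence Lemma~\ref{lem:estimates}(1) gives
\[
 \sum_{h\in\mathcal F}w(h)\,|\tau_h^*\mu-\mu|\bigl(E_h(s_j)\bigr)\leq3s_j\delta_j.
\]
By Lemma~\ref{lem:renewal}, some $h\in\mathcal F$ satisfies $|\tau_h^*\mu-\mu|(E_h(s_j))\leq6s_j\delta_j$.

Select such a map $\tau_h$ for each $j$. A subsequence converges locally uniformly on $B_3$ to a map $\id+v$ with $e^{-t_0}\leq\|v\|_{B_2}\leq\varepsilon$. Every compact subset of $B_1\setminus\{v=0\}$ eventually lies in the sets $E_h(s_j)$. So $(\id+v)^*\mu=\mu$ on $B_1\setminus\{v=0\}$, and therefore on $B_1$. This contradicts Lemma~\ref{lem:exact}.
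\end{proof}

\section{Local rigidity and proof of Theorem~\ref{B}}\label{sec:local}

Fix $g\in\End^k_{d'}$ with $d'\geq2$. Fix also a chart, a constant $\theta$ and sets $\Hc_n$ as in Lemma~\ref{lem:branches}. For $M\geq1$ and $\delta>0$, let $\mathcal K(M,\delta)$ be the set of holomorphic maps $\phi:B_4\to\Pk$ such that, for some $c\in[M^{-1},M]$,
\[
 \int_{B_4}\phi^*T_g\wedge\omega^{k-1}\leq M,\qquad|\phi^*\mu_g-c\mu|(B_4)\leq\delta.
\]

\begin{lem}\label{lem:finite}
If $\mu$ has no infinitesimal symmetry, then for every $M$ there is $\delta>0$ such that $\mathcal K(M,\delta)$ is finite.
\end{lem}

\begin{proof}
Otherwise there are pairwise distinct maps $\phi_j\in\mathcal K(M,1/j)$, and we may assume that their constants $c_j$ converge to some $c>0$.

The currents $\phi_j^*T_g$ have bounded mass on $B_4$. So they have plurisubharmonic potentials $u_j$ on $B_1$ that are bounded in $L^1(B_1)$. Let $G$ be the homogeneous Green function of a lift of $g$. Recall that $G-\log\|\cdot\|$ is bounded. If $\tilde\phi_j:B_1\to\C^{k+1}\setminus\{0\}$ lifts $\phi_j$, then $G\circ\tilde\phi_j-u_j$ is pluriharmonic. After multiplying $\tilde\phi_j$ by a nowhere vanishing holomorphic function, this difference is zero. Then $\log\|\tilde\phi_j\|$ is bounded in $L^1(B_1)$. Hence a subsequence of $\tilde\phi_j$ converges locally uniformly to a holomorphic map $\tilde\phi\not\equiv0$.

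Outside the zeros of $\tilde\phi$, the maps $\phi_j$ converge locally uniformly to $\phi:=[\tilde\phi]$, and $\phi^*\mu_g=c\mu$. Therefore $\phi$ has generic rank $k$, and it is a local biholomorphism at some point of $J$. On a small ball $\Omega$ about this point, $\tau_j:=\phi_{j+1}^{-1}\phi_j$ is defined for large $j$, is injective, and tends to the identity. Moreover,
\[
 c_{j+1}\tau_j^*\mu-c_j\mu=\tau_j^*(c_{j+1}\mu-\phi_{j+1}^*\mu_g)+(\phi_j^*\mu_g-c_j\mu),
\]
so $|\tau_j^*\mu-\mu|(\Omega)\to0$. Proposition~\ref{prop:discrete} gives $\phi_j=\phi_{j+1}$ for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Assume (1), and let $\sigma$ be as in (2). If $\sigma$ had rank less than $k$ everywhere, its image would be $\mu_g$-null. So $\sigma$ is a local biholomorphism outside a $\mu$-null set, and $\nu:=\sigma^*\mu_g$ is not singular with respect to $\mu$.

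By the Lebesgue--Besicovitch theorem, there are $x_0\in J\cap\Omega$ and $c,M_0>0$ such that the small balls $O$ about $x_0$ with $\mu(\partial O)=0$ satisfy
\[
 (\sigma^*T_g\wedge T_f^{k-1})(\overline O)\leq M_0\mu(O),\qquad
 |\nu-c\mu|(O)=o(\mu(O)),
\]
the latter as the radius tends to $0$. Put $M:=\max\{16d'M_0/\theta,\ c^{-1},\ cd'^k\}$, and take $\delta$ from Lemma~\ref{lem:finite}. Fix such a ball $O$, relatively compact in a ball $U\Subset\Omega$, with
\[
 8d'^k|\nu-c\mu|(O)\leq\delta\theta\mu(O).
\]

Define $m=m(n)$ by $d^n\leq d'^m<d'd^n$. Put $c_n:=cd'^{km}d^{-kn}\in[M^{-1},M]$, and $\phi_h:=g^m\sigma h$ for $h\in\Hc_n(O)$. For large $n$, we have $\#\Hc_n(O)\geq\frac12\theta\mu(O)d^{kn}$. Since the images of the branches are disjoint, and $\sigma^*T_g\wedge\omega_n^{k-1}$ converges to $\sigma^*T_g\wedge T_f^{k-1}$, we also have
\begin{align*}
 \sum_h\int_{B_4}\phi_h^*T_g\wedge\omega^{k-1}
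 &\leq d'^md^{(k-1)n}\int_O\sigma^*T_g\wedge\omega_n^{k-1}\leq2d'M_0\mu(O)d^{kn},\\
 \sum_h|\phi_h^*\mu_g-c_n\mu|(B_4)
 &\leq d'^{km}|\nu-c\mu|(O)\leq\tfrac18\delta\theta\mu(O)d^{kn}.
\end{align*}
The averages over $h$ are thus at most $M/4$ and $\delta/4$. So $\phi_h\in\mathcal K(M,\delta)$ for at least half of the branches $h\in\Hc_n(O)$.

This set is finite. Hence there are a map $\phi$ and $\theta'>0$ such that, for infinitely many $n$, at least $\theta'd^{kn}$ branches satisfy $\phi_h=\phi$. Apply Lemma~\ref{lem:alg} with $S_n=\tilde g^m\circ\tilde\sigma$, where $\tilde g$ lifts $g$ and $\tilde\sigma$ lifts $\sigma$ near $\overline U$. It shows that the Zariski closure $Z_*$ of the graph of $\phi$ has dimension $k$.

Let $Z$ be the Zariski closure of the graph of $\sigma$. It is irreducible, dominates both factors, and is the closure of any nonempty open piece of the graph. The finite map $f^n\times g^m$ sends such a piece onto the graph of $\phi$. So $(f^n\times g^m)(Z)=Z_*$ for infinitely many pairs $(n,m)$, and $\dim Z=k$. Comparing two pairs gives $a,b\geq1$ with $(f^a\times g^b)(Z_*)=Z_*$. The degree of this self-map of $Z_*$ can be computed with either projection, so $d^{ka}=d'^{kb}$. Finally, for large $i$,
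\[
 (f^a\times g^b)^i(Z)=(f^{ia-n}\times g^{ib-m})(Z_*),
\]
and the right side is invariant under $f^a\times g^b$. This proves (2).

Conversely, the flow of an infinitesimal symmetry gives uncountably many maps $\sigma$ on a fixed ball that satisfy the hypothesis of (2) with $g=f$. A periodic subvariety of $f\times f$ has a Zariski dense set of periodic points \cite[Theorem~5.1]{Fak}. It is therefore defined over the algebraic closure of the field generated by the coefficients of $f$. So there are only countably many preperiodic subvarieties. Each one of dimension $k$ contains only finitely many graphs over the ball. Thus (2) fails.
\end{proof}

\section{Jets of infinitesimal symmetries and proof of Theorem~\ref{C}}\label{sec:jets}

For $x\in J$, let $\mathfrak g_x$ be the real Lie algebra consisting of $0$ and the infinitesimal symmetries at $x$. Let $\Jet^\ell$ be the bundle of $\ell$-jets of holomorphic vector fields on $\Pk$. Thus $\Jet^0=T:=T\Pk$, and the kernel of $\Jet^\ell\to\Jet^{\ell-1}$ is $\Sym^\ell T^*\otimes T$. Away from its critical points, $f$ induces fiberwise isomorphisms $f_*$ of $\Jet^\ell$.

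Let $W^\ell_x\subset\Jet^\ell_x$ be the \emph{complex} span of the jets of $\mathfrak g_x$. Its dimension is lower semicontinuous on $J$, and $f_*W_x^\ell=W^\ell_{f(x)}$ when $x$ is not critical. By ergodicity, the dimension attains its maximum $r_\ell$ on a relatively open set $J_\ell\subset J$ of full measure.

Throughout this section, we suppose that an infinitesimal symmetry exists. It cannot vanish identically on $J$ near its base point, so $r_\ell\geq1$.

\subsection{Algebraicity of the jet spaces}
Fix $\ell$ and put $r=r_\ell$. Choose a ball $\Omega$ with $\varnothing\neq J\cap\Omega\subset J_0\cap\cdots\cap J_\ell$ on which there are infinitesimal symmetries $\zeta_1,\ldots,\zeta_r$ with everywhere $\C$-independent $\ell$-jets. These jets span a subbundle $W$ of $\Jet^\ell|_\Omega$, and $W_x=W^\ell_x$ for $x\in J\cap\Omega$. Let $\Sigma_\ell\subset\Gr_r(\Jet^\ell)$ be the Zariski closure of the section $x\mapsto W_x$. It is irreducible, and the points $W_x$ with $x\in J\cap\Omega$ are Zariski dense in it.

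\begin{lem}\label{lem:jetalg}
We have $\dim\Sigma_\ell=k$ and $f_*\Sigma_\ell=\Sigma_\ell$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:branches} to $\Omega$, and use the resulting chart to trivialize $\Jet^\ell$. For $h\in\Hc_n(B_4)$, the identity
\begin{equation}\label{eq:invariantW}
 (f^n)_*W_{h(y)}=W_y
\end{equation}
holds on $J\cap B_4$, hence on $B_4$. Such branches exist for all large $n$. So $(f^n)_*\Sigma_\ell=\Sigma_\ell$ for all large $n$, and $f_*\Sigma_\ell=\Sigma_\ell$.

Write $F^n(1,x)=(Q_n(x),P_n(x))$, so that $f^n=P_n/Q_n$. The matrices of $(f^n)_*$ and of its inverse on $\ell$-jets are given by universal polynomials in $(\det Df^n)^{-1}$ and the derivatives of $f^n$. Hence, for suitable positive integers $a,b$ independent of $n$,
\[
 S_n(x):=Q_n(x)^a\,(\det Df^n(x))^b\bigwedge_{i=1}^r(f^n)_*\,j^\ell_x\zeta_i
\]
is a universal polynomial in $P_n,Q_n,\zeta_i$ and their derivatives. Cauchy's estimates give $\log\|S_n\|\leq Cd^n$ on $B_5$.

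Let $h\in\Hc_n(B_4)$. On $h(B_1)$ we have $|f^n|<1$, so $\log|Q_n|\geq-Cd^n$. Also $|\det Df^n|$ is bounded below there, since $Dh$ is bounded on $B_1$. It follows that the inverse of $(f^n)_*$ on $\ell$-jets has norm at most $\exp(Cd^n)$ there, after enlarging $C$. Thus $\log\|S_n\circ h\|\geq-C'd^n$ on $B_1$. By \eqref{eq:invariantW}, $[S_n\circ h]$ is the Pl\"ucker image of $W$. Lemmas~\ref{lem:branches}(2) and~\ref{lem:alg} now give $\dim\Sigma_\ell=k$.
\end{proof}

\subsection{Degeneration along the critical locus}

\begin{lem}\label{lem:pure}
Suppose that $f$ is not PCF, that $r_0=k$, and that $\ell\geq1$. Then a general $W\in\Sigma_\ell$ contains a jet $\lambda^\ell\otimes v\in\Sym^\ell T^*\otimes T$ with $\lambda(v)\neq0$.
\end{lem}

\begin{proof}
The condition is constructible. Suppose that it fails generically. Then there is a proper algebraic set $Z\subset\Pk$ outside which $\Sigma_\ell\to\Pk$ is a finite unramified covering, every $W\in\Sigma_\ell$ projects onto $T$, and no $W$ contains such a jet.

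Let $R$ be a critical component that is not preperiodic. The hypersurfaces $f^i(R)$ are pairwise distinct. So are the hypersurfaces $H_j$, where $H_j$ is any component of $f^{-j}(R)$. We can therefore choose $H=H_j$ and $n>j$ such that neither $H$ nor $f^n(H)$ lies in $Z$. Near a general point $x\in H$ and its image, there are local coordinates in which
\[
 f^n(z_1,\ldots,z_k)=(z_1^b,z_2,\ldots,z_k),\qquad b\geq2.
\]

Let $W$ be a local sheet of $\Sigma_\ell$ near $x$, and put $z_t:=(t,0,\ldots,0)$. Along a sequence $t\to0$, the spaces $(f^n)_*W_{z_t}$ lie on one local sheet of $\Sigma_\ell$ near $f^n(x)$, and this sheet projects onto $T$. Hence there are polynomial vector fields $\xi_t=\sum_ia_{i,t}\partial_i$, of degree at most $\ell$ and with bounded coefficients, such that $a_{1,t}(f^n(z_t))\to1$ and the $\ell$-jet at $z_t$ of
\[
 (f^n)^*\xi_t=b^{-1}z_1^{1-b}\,(a_{1,t}\circ f^n)\,\partial_1+\sum_{i\geq2}(a_{i,t}\circ f^n)\,\partial_i
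\]
belongs to $W_{z_t}$.

In this jet, the coefficient of $(z_1-t)^\ell\partial_1$ is asymptotic to $b^{-1}\binom{1-b}{\ell}t^{1-b-\ell}$, and the binomial coefficient is nonzero. Every other coefficient is $O(|t|^{2-b-\ell})$. Multiplying by $t^{b+\ell-1}$ and letting $t\to0$, we get $z_1^\ell\partial_1\in W_x$. This contradicts $x\notin Z$.
\end{proof}

\begin{prop}\label{prop:full}
If $f$ is not PCF and has no periodic plane field, then $W_x^\ell=\Jet^\ell_x$ for every $\ell\geq0$ and every $x\in J_\ell$.
\end{prop}

\begin{proof}
We use induction on $\ell$. If $r_0<k$, then $\Sigma_0$ is a periodic plane field. So $r_0=k$. Let $\ell\geq1$. By induction, a general $W\in\Sigma_\ell$ projects onto $\Jet^{\ell-1}$. It suffices to show that
\[
 \mathfrak s(W):=W\cap(\Sym^\ell T^*\otimes T)
\]
is all of $\Sym^\ell T^*\otimes T$.

\emph{The case $\ell=1$.} For $x\in J\cap\Omega$, the space $\mathfrak s(W_x)\subset\End(T_x)$ consists of the linear parts of the elements of $\mathfrak g_x+i\mathfrak g_x$ that vanish at $x$. It is thus a Lie subalgebra. By density, so is $\mathfrak s:=\mathfrak s(W)$ for general $W$. By Lemma~\ref{lem:pure}, it contains a projection $\pi=\lambda\otimes v$ with $\lambda(v)=1$.

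Suppose that, for general $W$, the $\mathfrak s$-module $T$ is not a direct sum of isomorphic simple modules. The isotypic components of its socle then form a finite nonempty set of nonzero proper subspaces of $T$. This set depends constructibly on $W$ and is compatible with $f_*$. These subspaces therefore sweep out finitely many plane fields, which $f_*$ maps to one another. One of them is periodic, contrary to our hypothesis. So $T$ is a sum of isomorphic simple modules. Since $\pi$ has rank one, $T$ is simple.

For $A\in\mathfrak s$, the element $(1-\pi)A\pi$ is an eigencomponent of $A$ under $\ad\pi$, so it lies in $\mathfrak s$. Hence $\lambda\otimes Av\in\mathfrak s$. Applying this to $[A,\lambda\otimes w]$ shows that $\{w\mid\lambda\otimes w\in\mathfrak s\}$ is a submodule of $T$. It contains $v$, so it equals $T$. Dually, $T^*\otimes v\subset\mathfrak s$. Taking brackets gives $\mathfrak s=\End(T)$.

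\emph{The case $\ell\geq2$.} Choose $x\in J\cap\Omega$ such that $W_x$ contains a jet as in Lemma~\ref{lem:pure}. Since $W_x^1=\Jet^1_x$, the Lie algebra $\mathfrak g_x+i\mathfrak g_x$ contains fields that vanish at $x$ and have any prescribed linear part. Taking brackets with them shows that $\mathfrak s(W_x)$ is stable under $\mathfrak{gl}(T_x)$, hence under $\GL(T_x)$. It therefore contains every $\lambda^\ell\otimes v$ with $\lambda(v)\neq0$. These tensors span $\Sym^\ell T_x^*\otimes T_x$.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Suppose that $f$ is not PCF and has no periodic plane field. Choose $x\in\bigcap_\ell J_\ell$ and coordinates $z$ centered at $x$. Let $\mathfrak w=\varprojlim\Jet^\ell_x$ be the Lie algebra of formal vector fields, and let $\mathfrak m_N$ be the subspace of fields vanishing to order at least $N$. A field $\xi\notin\mathfrak m_1$ equals $\partial_1$ in suitable formal coordinates. So
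\begin{equation}\label{eq:ad}
 (\ad\xi)^N\mathfrak m_N=\mathfrak w\qquad(\xi\notin\mathfrak m_1,\ N\geq1).
\end{equation}
A nonzero ideal of $\mathfrak w$ is stable under the $\ad\partial_i$, so it contains such a field $\xi$. By \eqref{eq:ad}, $\mathfrak w$ is simple.

Let $\mathfrak a$ be the closure of $\mathfrak g_x$ in $\mathfrak w$. The map $\mathfrak a\times\mathfrak a\to\mathfrak w$, $(\xi,\eta)\mapsto\xi+i\eta$, has dense image by Proposition~\ref{prop:full}. It is a continuous linear map between inverse limits of finite-dimensional real vector spaces, that is, between linearly compact spaces. Hence it is surjective and open. In particular, $\mathfrak a\cap i\mathfrak a$ is an ideal of $\mathfrak w$.

We claim that some element of $\mathfrak a$ has the same $1$-jet as $E:=\sum z_i\partial_i$. This is clear if $\mathfrak a=\mathfrak w$. Otherwise $\mathfrak w=\mathfrak a\oplus i\mathfrak a$, and the conjugation $\kappa$ with respect to $\mathfrak a$ is a continuous antilinear involution of the Lie algebra $\mathfrak w$. Then $\kappa(\mathfrak m_1)$ is a proper open subalgebra, so it contains some $\mathfrak m_N$. By \eqref{eq:ad}, it is contained in $\mathfrak m_1$. Hence $\kappa(\mathfrak m_1)=\mathfrak m_1$.

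A field in $\mathfrak m_1$ acts on $\mathfrak w/\mathfrak m_1=T_x$ by minus its linear part. Since $\ad E$ acts as $-\id$, so does $\ad(\kappa E)=\kappa(\ad E)\kappa^{-1}$. Thus $\frac12(E+\kappa E)\in\mathfrak a$ has the $1$-jet of $E$, as claimed.

Consequently, some $\xi\in\mathfrak g_x$ satisfies $\xi(z)=z+O(|z|^2)$. Let $\varphi$ be a smooth radial function that has negative radial derivative on a small punctured ball about $x$ and vanishes outside this ball. Then $\xi\varphi<0$ on the punctured ball, which has positive measure. So $\int\xi\varphi\,d\mu<0$, a contradiction.\qed

\section{General endomorphisms and proof of Theorem~\ref{A}}\label{sec:general}

Let $k,d\geq2$. We use the following properties of every $f\in U_{d,k}$, all proved in \cite{Z1}. Here $m\geq1$, and $Y$ is a normal irreducible projective variety of dimension $k$.
\begin{enumerate}
\item[(Z0)] The critical hypersurface $R_f$ is irreducible, and $f$ is not PCF \cite[Section~2]{Z1}.
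\item[(Z1)] A dominant rational map commuting with $f^m$ lies in $\langle f\rangle$ \cite[Theorem~A]{Z1}.
\item[(Z2)] If $p:Y\dashrightarrow\Pk$ and $u:Y\dashrightarrow Y$ are dominant and $f^mp=pu$, then $p=f^s\beta$ and $u=\beta^{-1}f^m\beta$, with $s\geq0$ and $\beta$ birational \cite[Theorem~B]{Z1}.
\item[(Z3)] If $f^m=PQ$ with $Q:\Pk\dashrightarrow Y$ and $P:Y\dashrightarrow\Pk$ dominant, then $Q=\beta^{-1}f^j$ and $P=f^{m-j}\beta$, with $0\leq j\leq m$ and $\beta$ birational. If $P$ and $Q$ are finite morphisms, $\beta$ is an isomorphism \cite[Theorem~4.1]{Z1}.
\item[(Z4)] If $\beta\in\PGL_{k+1}(\C)$ and $f^m\beta=f^m$, then $\beta=\id$ \cite[Theorem~4.2]{Z1}.
\item[(Z5)] If $H$ is a dominant rational self-map of $\Pk$, $v$ is an endomorphism, and $Hf^m=vH$, then $H=\alpha f^t$ and $v=\alpha f^m\alpha^{-1}$, with $t\geq0$ and $\alpha\in\PGL_{k+1}(\C)$ \cite[Theorem~6.2]{Z1}.
\end{enumerate}

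\subsection{Absence of periodic plane fields}

\begin{prop}\label{prop:nofield}
No $f\in U_{d,k}$ has a periodic plane field.
\end{prop}

\begin{proof}
Suppose that $(f^m)_*\Sigma=\Sigma$.

\emph{Step 1: $\Sigma$ is single-valued.} Apply (Z2) to the normalization of $\Sigma$, its projection $p$ to $\Pk$, and $u=(f^m)_*$. Since $u$ is injective on a general fiber of $p$, the map $f^m$ is injective on a general fiber of $f^s$. This forces $s=0$. So $p$ is birational, and $\Sigma$ is an $f^m$-invariant rational distribution $\mathcal D$ of some codimension $q$, with $0<q<k$.

\emph{Step 2: infinitely many hypersurfaces are tangent to $\mathcal D$.} The distribution is the kernel of a generically decomposable form $\varpi\in H^0(\Pk,\Omega^q(a))$ that vanishes on no hypersurface. Necessarily $a>0$. Invariance gives $(f^m)^*\varpi=P\varpi$, where $\deg P=a(d^m-1)>0$.

Call an irreducible hypersurface \emph{tangent} if $\varpi$ pulls back to zero on its smooth part. The restriction of $f^m$ to a hypersurface is generically \'etale onto its image. Hence $f^m(H)$ is tangent whenever $H$ is tangent or is a component of $\{P=0\}$. In the latter case $f^m$ is ramified along $H$, because $\varpi$ does not vanish along $f^m(H)$. So $f^m(H)=f^j(R_f)$ for some $j\geq1$. By (Z0), the tangent hypersurfaces $f^{j+im}(R_f)$, $i\geq0$, are pairwise distinct.

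\emph{Step 3: $\mathcal D$ has a rational first integral.} This is the argument of Darboux and Jouanolou \cite{Jou}. Let $P_i$ be equations of these hypersurfaces, and view $\varpi$ as a polynomial form on $\C^{k+1}$. The forms $\varpi\wedge dP_i/P_i$ are polynomial of a fixed degree, so they span a finite-dimensional space. Hence the closed rational forms
\[
 \eta=\sum_ic_i\,\frac{dP_i}{P_i}\qquad\text{with}\qquad\sum_ic_i\deg P_i=0,\quad\varpi\wedge\eta=0,
\]
make up an infinite-dimensional complex vector space. All of them vanish on $\mathcal D$.

Let $L:=\C(\Pk)$, and choose among these forms a maximal $L$-independent family $\eta_1,\ldots,\eta_s$. Some other form in this space is $\sum\varphi_i\eta_i$, with $\varphi_i\in L$ not all constant. Differentiating gives $\sum d\varphi_i\wedge\eta_i=0$. By Cartan's lemma, each $d\varphi_i$ is an $L$-linear combination of $\eta_1,\ldots,\eta_s$. So the field
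\[
 K:=\{\varphi\in L\mid d\varphi\text{ vanishes on }\mathcal D\}
\]
is larger than $\C$.

\emph{Step 4: conclusion.} The field $K$ is a proper subfield of $L$, is algebraically closed in $L$, and is stable under $(f^m)^*$. It defines an invariant rational fibration whose general fiber is irreducible, of some dimension $c\geq1$.

Let $n$ be a positive multiple of $m$. The closures of the general fibers all have the same degree. So $f^n$ maps one of them onto another with topological degree $d^{cn}$. This means that the compositum $K\cdot(f^n)^*L$ has index $d^{cn}$ in $L$. By (Z3), it equals $(f^j)^*L$, where $kj=cn$. Thus a nonconstant $\varphi\in K$ factors through $f^j$ for arbitrarily large $j$. Its polar divisor then has degree at least $d^j$ for all these $j$, which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
By (Z0), Proposition~\ref{prop:nofield} and Theorem~\ref{C}, the measure $\mu_f$ has no infinitesimal symmetry. So Theorem~\ref{B}(2) applies.

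We start with (3). If $\alpha,s,m,n$ exist, then $\sigma^*\mu_g=d^{k(n-m)}\mu_f$ on $\Omega$, and therefore $\sigma_*(\mu_f|_\Omega)\not\perp\mu_g$.

Conversely, assume this nonsingularity, and let $Z$ be the Zariski closure of the graph of $\sigma$. Replacing $(a,b)$ by a multiple, we may assume that $Z_*:=(f^a\times g^b)(Z)$ is invariant under $f^a\times g^b$. Let $Y$ be its normalization, with projections $p,q$ and induced self-map $u$. By (Z2), $p=f^r\beta$ and $u=\beta^{-1}f^a\beta$. Then $H:=q\beta^{-1}$ satisfies $Hf^a=g^bH$. By (Z5), $H=\alpha f^t$ and $g^b=\alpha f^a\alpha^{-1}$.

The map $\alpha^{-1}g\alpha$ commutes with $f^a$, so it equals some $f^s$ by (Z1). Moreover, $Z_*=\{(f^r(z),\alpha f^t(z))\mid z\in\Pk\}$. So $f^t(x)=f^r\alpha^{-1}(y)$ for all $(x,y)\in Z_*$. Taking $(x,y)=(f^a(z),g^b\sigma(z))$ with $z\in\Omega$ gives
\[
 f^{r+a}\alpha^{-1}\sigma=f^{t+a}.
\]
This proves (3).

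For (2), take $\sigma=\id$ in (3). Then $f^m\alpha^{-1}=f^n$. Comparing degrees gives $m=n$, and (Z4) gives $\alpha=\id$. Hence $g=f^s$.

For (1), take $g=f$ and $\sigma=h$ on the complement of the indeterminacy locus. Then $s=1$, and $\alpha$ commutes with $f$, so $\alpha=\id$ by (Z1). Thus $f^mh=f^n$, and we may assume that $m,n\geq1$. The closure of the graph of $h$ lies in $\{f^n(x)=f^m(y)\}$, so it is finite over both factors. Since $\Pk$ is normal, $h$ is a finite morphism. By (Z3), $h=\beta^{-1}f^j$ and $f^m=f^{n-j}\beta$ for an automorphism $\beta$. Then $n-j=m$, and (Z4) gives $h=f^j$.\qed

\subsection{Proofs of the applications}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
(1) Let $h$ be nonconstant with $hf^m=f^mh$. If $h$ were not dominant, $\ker Dh$ would be a periodic plane field, contrary to Proposition~\ref{prop:nofield}. So (Z1) applies.

(2) By Theorem~\ref{A}, $\mu_g\neq\mu_f$. Yuan and Zhang \cite[Theorem~1.4]{YZ} proved that two polarized endomorphisms with a Zariski dense set of common preperiodic points have the same equilibrium measure. This gives the first assertion. Since the preperiodic points of $f$ are Zariski dense, $f$ and $g$ have different sets of preperiodic points. By Beaumont \cite[Theorem~1.1]{Bea}, two such endomorphisms, polarized by the same line bundle, generate a free semigroup of rank two.
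\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ritt}]
If $g$ commutes with $f$, then $\mu_g=\mu_f$, by the argument following Theorem~\ref{A}. Apply Theorems~\ref{B} and~\ref{C} with $\sigma=\id$. There are $a,b\geq1$ such that $Z_*:=\{(f^a(z),g^b(z))\mid z\in\Pk\}$ is invariant under $f^a\times g^b$. On $Z_*$ we have $g^b(x)=f^a(y)$. Evaluating at $(f^{2a}(z),g^{2b}(z))$ gives $f^a\circ(f^ag^b)=g^b\circ(f^ag^b)$. Since $f^ag^b$ is surjective, $f^a=g^b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
We follow the reduction in \cite[Section~5.2]{Z1}. Write $f_\Pi$ for the restriction of $f$ to the hyperplane at infinity. The following facts about regular polynomial endomorphisms are proved in \cite[Sections~1.2 and~2.1]{Z2}.
\begin{itemize}
\item If $\mu_g=\mu_f$, then $\mu_{g_\Pi}=\mu_{f_\Pi}$.
\item If $\mu_g=\mu_f$ and $g_\Pi=f_\Pi$, then $g=\gamma f$ for an affine automorphism $\gamma$ preserving $J_f$. Conversely, every such $\gamma$ satisfies $\mu_{\gamma f}=\mu_f$.
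\item A general $f\in\Poly_d^k$ is the only element of $\Poly_d^k$ with equilibrium measure $\mu_f$.
\end{itemize}
Take $f$ as in the third fact, with $f_\Pi\in U_{d,k-1}$; this is still a general condition. If $\mu_g=\mu_f$, the first fact and Theorem~\ref{A}(2) give $g_\Pi=f_\Pi^s$ for some $s\geq1$. The second fact, applied to $f^s$, gives $g=\gamma f^s$ with $\gamma(J_f)=J_f$. Then $\mu_{\gamma f}=\mu_f$, so $\gamma f=f$. Hence $\gamma=\id$ and $g=f^s$.
\end{proof}

\end{document}
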